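# Degree-free bounds in Lehmer's problem and the optimal rate in the Boyd–Lawton theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Boyd–Lawton limit theorem with an error term of optimal order, for all polynomials and in all dimensions. We deduce that an integer polynomial with $k$ terms, in any number of variables, has logarithmic Mahler measure $0$ or at least $c/k^3$. The previous bound was doubly exponentially small in $k$. We also prove that an irreducible integer polynomial in one variable, of length $L$, has measure $0$ or at least $c/(\log L)^3$. The previous bound was $c/L$.

## 1. Introduction

For a nonzero Laurent polynomial $P$, let $m(P)$ be the mean of $\log|P|$ on the unit torus, and let $M(P)=e^{m(P)}$. The letters $c,C$ denote positive absolute constants, which may change from line to line.

Lehmer asked whether the positive values of $m$ on integer polynomials are bounded away from $0$. The best established general result is Dobrowolski's [D1]: in one variable and degree $D\ge3$, a positive measure is at least $c(\log\log D/\log D)^3$. (A solution of Lehmer's problem was announced in [V], but the current literature, for example [JT], treats the problem as open.)

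With Lehmer's question in view, Boyd [B1, B2] and Lawton [L] showed that measures in several variables are limits of measures in one variable. Condon [C] studied the error in this limit. We bound that error uniformly, and sharply enough to apply it to Lehmer's question.

### 1.1. Polynomials with $k$ terms

Let $f$ be an integer polynomial with $k$ nonzero terms and $m(f)>0$. Dobrowolski, Lawton and Schinzel [DLS] gave the first lower bound depending only on $k$. It was improved in [D2], and then in [D3] to
$$M(f)\ge 1+\exp\bigl(-0.785\cdot 3^{\lfloor (k-2)/4\rfloor}k^2\log k\bigr).$$
The paper [D3] also gives $1+0.31/k!$ when $f$ has no cyclotomic factor, and $1+0.17/(2^jj!)$ with $j=\lceil k/2\rceil$ when $f$ is irreducible. To my knowledge these are the best previous bounds; see [S1, DS].

**Theorem 1.** *Let $f$ be a Laurent polynomial with integer coefficients and $k$ nonzero terms, in any number of variables. If $m(f)>0$, then*
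$$m(f)\ge c/k^3 .$$

No assumption is made on the factorization of $f$. Theorem 6 below is a more general statement that contains both Theorem 1 and Dobrowolski's bound.

### 1.2. Polynomials of given length

The length $L(f)$ is the sum of the absolute values of the coefficients. For irreducible $f\in\mathbb Z[x]$ with $m(f)>0$, Mignotte [M] proved $m(f)\ge(\log 2)/(2L(f))$, and Stewart proved a bound of the same order; see [S1]. We improve this exponentially. Write $\|f\|=\max_{|z|=1}|f(z)|$.

**Theorem 2.** *If $f\in\mathbb Z[x]$ is irreducible and $m(f)>0$, then*
$$m(f)\ge \frac{c}{(\log\|f\|)^3}\ge\frac{c}{(\log L(f))^3}.$$

### 1.3. The Boyd–Lawton theorem

Let $N$ be a free abelian group of finite rank. Write an element of $\mathbb C[N]$ as $P=\sum_{j=1}^k c_jx^{a_j}$, with distinct $a_j\in N$ and nonzero $c_j$. A homomorphism $\pi:N\to N'$ to another such group defines the *monomial substitution* $P^\pi=\sum c_jx^{\pi(a_j)}$.

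Take $N=\mathbb Z^n$ with the maximum norm. Let $d=\max\|a_i-a_j\|$, and let $\rho(\pi)$ be the least norm of a nonzero vector in $\ker\pi$. The Boyd–Lawton theorem, as extended in [BGMP], says that $m(P^\pi)\to m(P)$ when $\rho(\pi)\to\infty$. The following rates were known.

* For a fixed $P(x,y)$ and the substitution $y=x^\rho$, Boyd [B2] obtained an error $O_P(\rho^{-1-\delta})$, with $\delta>0$ depending on $P$. Condon [C] obtained a full asymptotic expansion for generic $P$.
* For general $P$, Dimitrov and Habegger [DH] obtained a power saving. Brunault, Guilloux, Mehrabdollahei and Pengo [BGMP] obtained $O_{n,k}\bigl((\log\rho)^n(d/\rho)^{1/(k-1)}\bigr)$ for large $\rho=\rho(\pi)$.

**Theorem 3.** *Let $P\in\mathbb C[N]$ have $k$ terms. Fix any norm on $N\otimes\mathbb R$ for which $\|a_i-a_j\|\le1$ for all $i,j$. Suppose that $\ker\pi$ has rank $r$ and that all its nonzero vectors have norm at least $\rho>1$. Then*
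$$-\frac{Ckr^2}{\rho}\ \le\ m(P^\pi)-m(P)\ \le\ \frac{Cr^2}{\rho}.$$
*In particular, for $N=\mathbb Z^n$ and $\rho(\pi)>d$,*
$$|m(P^\pi)-m(P)|\le Cn^2k\,d/\rho(\pi).$$

Among bounds independent of the coefficients, the order $1/\rho$ is optimal, and the factor $k$ cannot be replaced by $o(k)$. See §3.3.

Theorem 3 is proved in §3 and Theorem 1 is deduced from it in §4. The proof of Theorem 2, in §5, is independent of both.

## 2. Quoted results

**(F1)** [DS, Corollary 2] If $P$ has $k\ge2$ terms, then $M(P)\ge2^{2-k}\max|c_j|$. With the trivial upper bound, this gives for every $k\ge 1$
$$\bigl|m(P)-\log\max|c_j|\bigr|\le k .$$

**(F2)** (Nazarov's form of Turán's lemma [N].) Let $g(t)=\sum_{j=1}^k b_je^{i\lambda_jt}\not\equiv0$, with real $\lambda_j$. If $I$ is a bounded interval and $E\subset I$ has positive measure, then $\sup_I|g|\le(C|I|/|E|)^{k-1}\sup_E|g|$. Applying this to the sublevel sets of $|g|$ and integrating gives
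$$\frac1{|I|}\int_I\Bigl|\log|g|-\log\sup_I|g|\Bigr|\le Ck .$$

**(F3)** Let $\Gamma$ be a lattice in a normed space of dimension $r$, all of whose nonzero vectors have norm at least $\rho$. Then some surjective homomorphism $\xi:\Gamma\to\mathbb Z$ has dual norm at most $Cr/\rho$. This follows from Minkowski's first theorem, applied to $\Gamma$ and its dual, and the Bourgain–Milman inequality $\operatorname{vol}(B)\operatorname{vol}(B^\circ)\ge(c/r)^r$ for the unit ball $B$ [BM].

**(F4)** [D1] If $Y\ge3$ and $g\in\mathbb Z[x]$ has degree at most $e^Y$ and $m(g)>0$, then $m(g)\ge c(\log Y/Y)^3$. The reducible case follows by passing to an irreducible factor of positive measure.

**(F5)** (Riesz representation; see [HK, §4.2].) Let $\Psi\not\equiv-\infty$ be subharmonic on $\mathbb C$, with $\Psi(w)\le\delta\log^+|w|+O(1)$. Then $\nu=\frac1{2\pi}\Delta\Psi$ has mass at most $\delta$, and for some constant $b$,
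$$\Psi(w)=b+\int\bigl(\log|w-z|-\log^+|z|\bigr)\,d\nu(z)\qquad(w\in\mathbb C).$$

## 3. Proof of Theorem 3

Write $e(s)=e^{2\pi is}$ and $T_N=\operatorname{Hom}(N,S^1)$. An injection $N\to N'$ induces a surjection $T_{N'}\to T_N$, so it preserves $m$. Thus $m(P^\pi)$ depends only on $P$ and $\ker\pi$. The case $k=1$ is trivial, so assume $k\ge2$.

### 3.1. Imposing one relation

**Proposition 4.** *Let $v\in N$ be primitive, let $\pi:N\to N/\mathbb Zv$ be the quotient map, and suppose the $\pi(a_j)$ are distinct. Let $\xi:N\to\mathbb R$ be a homomorphism with $\xi(v)=1$ and $|\xi(a_i-a_j)|\le\delta$ for all $i,j$. Then*
$$-Ck\delta\le m(P^\pi)-m(P)\le\delta\log2 .$$

*Proof.* Multiplying $P$ by a monomial, we may assume $0\le\xi(a_j)\le\delta$. Let $H=\{x\in T_N:x^v=1\}$. This is a torus on which the characters $x^{a_j}$ are distinct. For $x\in H$ and $s\in\mathbb C$ put
$$F(x,s)=\sum_jc_jx^{a_j}e(\xi(a_j)s),\qquad \Phi(s)=\int_H\log|F(x,s)|\,dx .$$

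*Step 1: an exact formula for the error.* For real $s$, the map $a\mapsto e(\xi(a)s)$ is a point $g_s\in T_N$ with $g_s^v=e(s)$, and $F(x,s)=P(xg_s)$. Also $g_1\in H$, and $F(x,s+1)=F(xg_1,s)$ for all complex $s$. Hence $\Phi$ has period $1$, and
$$\Phi(0)=m(P^\pi),\qquad\int_0^1\Phi(s)\,ds=m(P).$$
By (F1),
$$\Bigl|\Phi(s)-\max_j\bigl(\log|c_j|-2\pi\xi(a_j)\operatorname{Im}s\bigr)\Bigr|\le k. \tag{1}$$

The function $\Phi$ is an average of subharmonic functions that are locally uniformly bounded above, so it is subharmonic. By Fubini's theorem, $\frac1{2\pi}\Delta\Phi$ is the average over $x$ of the zero-counting measures of the entire functions $F(x,\cdot)$.

Define $\Psi$ on $\mathbb C^\times$ by $\Psi(e(s))=\Phi(s)$. By (1), $\Psi(w)\le\delta\log^+|w|+O(1)$. So $\Psi$ extends subharmonically across $0$, and (F5) applies. Averaging over $|w|=1$ shows that $b=m(P)$. Setting $w=1$ gives
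$$m(P^\pi)-m(P)=\int\bigl(\log|1-z|-\log^+|z|\bigr)\,d\nu(z),\qquad\nu(\mathbb C)\le\delta. \tag{2}$$
The integrand is at most $\log2$, which proves the upper bound.

*Step 2: the singular part.* For $z=e(s)$ with $|\operatorname{Re}s|\le\frac12$, the integrand in (2) is at least $-C-\log^+(1/|2s|)$. At $z=0$ it vanishes. Therefore
$$m(P^\pi)-m(P)\ge-C\delta-\int_HJ(x)\,dx,\qquad J(x)=\sum_{s:\,F(x,s)=0}\log^+\frac1{|2s|},$$
where zeros are counted with multiplicity. It remains to show $\int_HJ\le Ck\delta$.

The average number of zeros of $F(x,\cdot)$ in $|s|<\frac12$ is at most $\nu(\mathbb C)$. So the set $\Omega=\{J>0\}$ has measure at most $\delta$. When $F(x,0)\ne0$, Jensen's formula gives
$$J(x)=\int_0^1\log\bigl|F(x,\tfrac12e(u))\bigr|\,du-\log|F(x,0)|. \tag{3}$$
By (1) and (3), $\int_HJ\le2k+\pi\delta$. This suffices if $\delta\ge\frac18$.

*Step 3: the case $\delta<\frac18$.* Choose a dense one-parameter subgroup $t\mapsto y_t$ of $H$. By the ergodic theorem, we can fix $x\in H$ such that the averages of $J(xy_t)$ and $1_\Omega(xy_t)$ over $[0,T]$ tend to $\int_HJ$ and $|\Omega|$.

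For each $s$, the function $t\mapsto F(xy_t,s)$ is a nonzero exponential sum with $k$ real frequencies. By (F2) and (3), every bounded interval $I$ has a constant $b_I$ with
$$\frac1{|I|}\int_I|J(xy_t)-b_I|\,dt\le Ck .$$
If $J(xy_t)$ vanishes on at least half of $I$, this forces $|b_I|\le Ck$. For such $I$ we get
$$\int_IJ(xy_t)\,dt\le Ck|I|. \tag{4}$$

For large $T$, the set $\Omega_T=\{t\in[0,T]:xy_t\in\Omega\}$ has density less than $\frac14$ in $[0,T]$. Take the maximal dyadic subintervals of $[0,T]$ in which its density exceeds $\frac14$. They are disjoint, cover $\Omega_T$ up to a null set, and have total length at most $4|\Omega_T|$. By maximality the density in each is at most $\frac12$, so (4) applies to each. Hence
$$\int_0^TJ(xy_t)\,dt\le Ck|\Omega_T|.$$
Divide by $T$ and let $T\to\infty$. ∎

### 3.2. The general case

Put $\Gamma_r=\ker\pi$. For $i=r,\dots,1$, use (F3) to choose a surjection $\xi_i:\Gamma_i\to\mathbb Z$ of dual norm at most $Ci/\rho$. Put $\Gamma_{i-1}=\ker\xi_i$, and pick $v_i\in\Gamma_i$ with $\xi_i(v_i)=1$. By the Hahn–Banach theorem, extend $\xi_i$ to $N\otimes\mathbb R$ without increasing its norm.

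Each $N/\Gamma_i$ is torsion-free and is the quotient of $N/\Gamma_{i-1}$ by $\mathbb Zv_i$. The map $\xi_i$ descends to $N/\Gamma_{i-1}$. The $a_j$ remain distinct in every $N/\Gamma_i$, because $\rho>1$. So Proposition 4 applies to $N/\Gamma_{i-1}\to N/\Gamma_i$ with $\delta=Ci/\rho$. Summing over $i$ proves Theorem 3. ∎

### 3.3. Sharpness

Let $n\ge2$ and substitute $y=x^n$, so that $\rho(\pi)=n$.

First take $P=n(1-x)+y$, for which $k=3$ and $d=1$. Suppose $n(1-x)+x^n=0$ with $|x|<1$. Then $|1-x|<1/n$, so $|\arg x|<\pi/(2n)$. Both summands then have positive real part, which is impossible. Thus $m(P(x,x^n))=\log n$. On the other hand,
$$m(P)=\log n+\frac1{2\pi}\int_{-\pi}^{\pi}\log^+\frac1{n|1-e^{it}|}\,dt\ge\log n+\frac1{\pi n}.$$
So the order $1/\rho$ is attained.

Next take $P=\sum_{0\le i,j<n}\binom{n^2-1}{i+nj}x^iy^j$, for which $k=n^2$ and $d=n-1$. Then $P(x,x^n)=(1+x)^{n^2-1}$ has measure $0$. Mahler's inequality $\max|c_j|\le2^{2(n-1)}M(P)$ gives $m(P)\ge(\log2-o(1))k$. So the factor $k$ is needed.

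## 4. Proof of Theorem 1

A substitution either has a short relation, which we impose, or it nearly preserves the measure. Smyth [S2] used this alternative qualitatively. Theorem 3 turns it into the following degree reduction.

**Proposition 5.** *Let $Q\in\mathbb C[\mathbb Z^n]$ have $k$ terms, with exponents at mutual Euclidean distances at most $B$, where $B\ge1$. Let $f=Q^\pi\ne0$ and $0<\varepsilon\le1$. Then there is a homomorphism $b:\mathbb Z^n\to\mathbb Z$ such that $|m(Q^b)-m(f)|\le\varepsilon$ and $Q^b$ is a monomial times a polynomial of degree at most $(Ckn^3B^2/\varepsilon)^n$.*

*Proof.* Put $R=C_1kn^2B/\varepsilon$, with $C_1\ge2$ a large absolute constant.

Start with $\Gamma_0=0$. If some $v\in\ker\pi\setminus\Gamma_i$ lies within Euclidean distance $R$ of $\mathbb R\Gamma_i$, put $\Gamma_{i+1}=\mathbb Z^n\cap(\mathbb R\Gamma_i+\mathbb Rv)$. Each step raises the rank by one and multiplies the covolume by at most $R$. The process stops at a primitive sublattice $\Gamma_t\subset\ker\pi$ of rank $t$ and covolume at most $R^t$.

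Identify $N=\mathbb Z^n/\Gamma_t$ with the orthogonal projection of $\mathbb Z^n$ to $\Gamma_t^\perp$. Let $P$ be the image of $Q$ in $\mathbb C[N]$. It is nonzero, since it maps to $f$. The map induced by $\pi$ on $N$ kills no nonzero vector of length at most $R$. Theorem 3, with the norm $|\cdot|/B$, therefore gives
$$|m(f)-m(P)|\le Ckn^2B/R\le\varepsilon/2 .$$
In the same way $|m(P^b)-m(P)|\le\varepsilon/2$ for every $b:N\to\mathbb Z$ that kills no nonzero vector of length at most $R$. We construct a small such $b$.

Let $s=n-t$. If $s=0$, take $b=0$. Otherwise, the lattice $\operatorname{Hom}(N,\mathbb Z)=\mathbb Z^n\cap\Gamma_t^\perp$ has the same covolume as $\Gamma_t$. By Minkowski's second theorem it contains independent vectors $b_1,\dots,b_s$ with $\prod|b_i|\le s^{s/2}R^t$. Put
$$M_i=\lfloor R|b_i|\rfloor,\qquad W_1=1,\qquad W_{i+1}=(M_i+1)W_i,\qquad b=\sum_{i=1}^sW_ib_i .$$
Let $0\ne v\in N$ with $|v|\le R$, and let $i$ be the largest index with $b_i(v)\ne0$. Then
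$$\Bigl|\sum_{j<i}W_jb_j(v)\Bigr|\le\sum_{j<i}W_jM_j=W_i-1,$$
so $b(v)\ne0$. Finally,
$$|b|\le\sum_iW_iM_i<W_{s+1}\le(2R)^ss^{s/2}R^t\le(2R\sqrt n)^n .$$
The exponents of $Q^b=P^b$ differ by at most $B|b|$, which gives the degree bound. ∎

Smyth [S2] showed that $0$ is isolated among the measures of the monomial substitutions of a fixed integer polynomial. We can now bound the gap.

**Theorem 6.** *Let $Q$ be as in Proposition 5, with integer coefficients, and put $Y=3n\log(3knB)$. Every nonzero $f=Q^\pi$ with $m(f)>0$ satisfies*
$$m(f)\ge c(\log Y/Y)^3 .$$

*Proof.* Write $m=m(f)$ and assume $m\le1$. Proposition 5 with $\varepsilon=m/2$ gives $g\in\mathbb Z[x]$ with $m/2\le m(g)\le3m/2$ and
$$\log\deg g\le Y':=C\bigl(Y+n\log(1/m)\bigr).$$
Since $m(g)>0$, (F4) gives $m\ge c(\log Y'/Y')^3$.

In particular $m^{-1/3}\le CY(1+\log(1/m))$, so $\log(1/m)\le C\log Y$. Since $n\log Y\le CY$, it follows that $Y'\le CY$. The theorem follows. ∎

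A polynomial with coefficients $c_1,\dots,c_k$ is a monomial substitution of $Q=c_1y_1+\dots+c_ky_k$. Take $n=k$ and $B=2$ in Theorem 6. Then $Y/\log Y\le Ck$, which proves Theorem 1. ∎

## 5. Proof of Theorem 2

The arithmetic input is Dobrowolski's congruence [D1]. We use it in a Hilbert-space inequality, which plays the role of the determinant of Cantor and Straus [CS]. Lemma 7 replaces the usual loss of $\log\deg f$ by a loss depending only on $\|f\|$.

Roots whose quotient is a root of unity are usually removed by induction on the degree. That induction does not control $\|f\|$, so we treat them directly in §§5.4–5.6.

For $y\ge0$ put
$$G(y,\theta)=\tfrac12\log(2\cosh y-2\cos\theta)=\log|1-e^{-y+i\theta}|+y/2 .$$
This function is increasing in $y$. For $\alpha=e^{a+i\theta}$ and $\beta=e^{b+i\varphi}$,
$$\log|\alpha-\beta|=\tfrac12(a+b)+G(|a-b|,\theta-\varphi). \tag{5}$$

### 5.1. An energy estimate

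**Lemma 7.** *Let $\theta_1,\dots,\theta_D$ be real, and put*
$$U(\theta,y)=\sum_{j=1}^D\log|1-e^{-y+i(\theta-\theta_j)}| .$$
*Suppose $U(\theta,0)\le\Lambda$ for all $\theta$. For each $0<\eta\le1$ there are $t_1,\dots,t_D>0$ with*
$$\sum_it_i\le C\eta\Lambda,\qquad-\sum_iU(\theta_i,t_i)\le CD\Lambda\log(e/\eta).$$

*Proof.* We may take $\Lambda=\max_\theta U(\theta,0)$, so that $0<\Lambda\le D\log2$. The function $V=\Lambda-U$ is positive and harmonic in $y>0$, and $V(\cdot,0)\ge0$ has mean $\Lambda$. Harnack's inequality gives $|\nabla V|\le V/y$. Moreover
$$\partial_yV=\frac{D-W}2,\qquad W(\theta,y)=\sum_jK(y,\theta-\theta_j),\qquad K(y,\theta)=\frac{\sinh y}{\cosh y-\cos\theta}>0 .$$
For $0<y\le1$ and $|\theta|\le\pi$, the kernel $K$ is comparable to $y/(y^2+\theta^2)$.

We have $V(\theta_i,y)\to\infty$ as $y\to0$, and $V(\theta_i,1)\le D\log2-D\log(1-e^{-1})<3D$. So we can choose $y_i\in(0,1)$ with
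$$V(\theta_i,y_i)=3Dy_i .$$
Harnack's inequality gives $W(\theta_i,y_i)\le7D$. By the estimate for $K$, this has two consequences:

(a) at most $CDy_i$ of the $\theta_j$ lie within $2y_i$ of $\theta_i$ modulo $2\pi$;

(b) $W(\theta_i,y)\le CDy_i/y$ for $0<y\le y_i$.

On the arc $I_i=[\theta_i-y_i,\theta_i+y_i]$, Harnack's inequality also gives $V(\theta,y_i)\ge3Dy_i/e\ge Dy_i$. Since $\partial_yV\le D/2$, we get

(c) $V(\theta,0)\ge Dy_i/2$ on $I_i$.

Select disjoint arcs $I_a$ greedily, in order of decreasing length. Each $I_i$ meets a selected $I_a$ with $y_a\ge y_i$, and then $\theta_i$ lies within $2y_a$ of $\theta_a$. By (a) and (c),
$$\sum_iy_i\le C\sum_aDy_a^2\le C\int_0^{2\pi}V(\theta,0)\,d\theta\le C\Lambda .$$
Put $t_i=\eta y_i$. By (b),
$$-U(\theta_i,t_i)\le V(\theta_i,t_i)\le3Dy_i+\frac12\int_{\eta y_i}^{y_i}W(\theta_i,y)\,dy\le CDy_i\log(e/\eta).$$
Summing over $i$ finishes the proof. ∎

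### 5.2. Setup

Since $m(f)>0$, Parseval's identity gives $\|f\|\ge\sqrt2$. We may assume that $f$ is monic with $f(0)=\pm1$, since otherwise $m(f)\ge\log2$. Replacing $f(x)=g(x^n)$ by $g$, we may also assume that $f\notin\mathbb Z[x^p]$ for every prime $p$.

Let $Z=\{\alpha_1,\dots,\alpha_D\}$ be the set of roots, let $\theta_i=\arg\alpha_i$, and put $\Lambda=\max(1,\log\|f\|)$. We have $\sum\log|\alpha_i|=0$ and $\sum\bigl|\log|\alpha_i|\bigr|=2m(f)$. By (5),
$$U(\theta,0)\le\log|f(e^{i\theta})|\le\Lambda .$$
(This projection of the roots to the circle is due to Schur.) So Lemma 7 applies.

**Vectors.** A *weighted set* is a finite Galois-stable set $S$ of algebraic units, with positive weights $h(\gamma)\ge\bigl|\log|\gamma|\bigr|$. Write $h(S)$ for the total weight. Define
$$v_S=\Bigl(n^{-1/2}\sum_{\gamma\in S}e^{n(-h(\gamma)+i\arg\gamma)}\Bigr)_{n\ge1}\in\ell^2 ,$$
where $\ell^2$ carries the real part of its usual inner product. For weighted sets $(S,h)$ and $(S',h')$, summing the logarithmic series gives
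$$\langle v_S,v_{S'}\rangle=\frac{|S|h'(S')+|S'|h(S)}2-\sum_{\gamma\in S,\ \gamma'\in S'}G\bigl(h(\gamma)+h'(\gamma'),\arg\gamma-\arg\gamma'\bigr). \tag{6}$$
If $S$ and $S'$ are disjoint, then $\operatorname{Res}(S,S')=\prod(\gamma-\gamma')$ is a nonzero integer. Also $\log|\gamma|$ sums to zero over each set. By (5) and the monotonicity of $G$,
$$\langle v_S,v_{S'}\rangle\le\frac{|S|h'(S')+|S'|h(S)}2-\log|\operatorname{Res}(S,S')|. \tag{7}$$

**Parameters.** Let $a$ be a small absolute constant, and let $A\ge1/a$ be a large one, chosen after $a$. The constants $c,C$ below depend on neither. Define $X>e$, $\ell$ and $\varepsilon$ by
$$\frac X{\log X}=A\Lambda^2,\qquad\ell=\log X,\qquad\varepsilon=\frac a{A\Lambda^3}.$$
Then $X\varepsilon=a\ell/\Lambda$ and $\varepsilon\ge X^{-3}$. **We assume $m(f)\le\varepsilon$ and derive a contradiction.**

Apply Lemma 7 with $\eta=cX^{-5}$, where $c$ is small enough that $\sum t_i\le\varepsilon/(2X)$. For any weights with $h(\alpha_i)\ge t_i$, monotonicity gives
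$$-\sum_{i,j}G\bigl(h(\alpha_i)+h(\alpha_j),\theta_i-\theta_j\bigr)\le-\sum_{i,j}G(t_i,\theta_i-\theta_j)\le-\sum_iU(\theta_i,t_i)\le CD\Lambda\ell. \tag{8}$$
From now on $h(\alpha_i)=\bigl|\log|\alpha_i|\bigr|+t_i$ and $v=v_Z$. Then $h(Z)\le3\varepsilon$, and (6) and (8) give $\|v\|^2\le CD\Lambda\ell$.

**Counting criterion.** Suppose that an integer $N\ge1$ and a vector $w$ satisfy
$$\langle v,w\rangle\le-\tfrac14ND\ell,\qquad\|w\|^2\le CD(N\Lambda\ell+N^2X\varepsilon). \tag{9}$$
The Cauchy–Schwarz inequality gives $N^2\le C(N\Lambda^2+aN^2)$. For $a$ small enough, (9) therefore implies $N\le C\Lambda^2$.

Let $\mu_n$ be the group of $n$-th roots of unity. For a prime $p$, the number $r_p=|Z\cap\mu_p\alpha|$ is the same for all $\alpha\in Z$. It is less than $p$, since $f\notin\mathbb Z[x^p]$. We count the primes in $(X,2X]$ in three classes: $r_p=1$, $\ 1<r_p<p-1$, and $r_p=p-1$.

### 5.3. Primes with $r_p=1$

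Suppose there are $N$ such primes. For each, $Z^p=\{\alpha^p:\alpha\in Z\}$ is a Galois orbit of size $D$. Give $\alpha^p$ the weight $ph(\alpha)$, so that the total weight is at most $6X\varepsilon$. Let $v_p$ be the resulting vector.

The orbits $Z$ and $Z^p$ are pairwise disjoint, because their maximal moduli are distinct powers of a number greater than $1$. The congruence $f(x^p)\equiv f(x)^p\pmod p$ shows that $p^D$ divides $\operatorname{Res}(Z^p,Z)=\prod_i f(\alpha_i^p)$. By (7),
$$\langle v,v_p\rangle\le CDX\varepsilon-D\ell\le-\tfrac14D\ell,\qquad\langle v_p,v_{p'}\rangle\le CDX\varepsilon\quad(p\ne p').$$

To bound $\|v_p\|^2$, insert the identity $G(py,p\theta)=\sum_{\omega\in\mu_p}G(y,\theta+\arg\omega)$ into (6). Use (8) for $\omega=1$, and (5) for $\omega\ne1$. This gives
$$\|v_p\|^2\le CDX\varepsilon+CD\Lambda\ell-\log\Bigl|\prod_{\omega\ne1}\prod_{i,j}(\omega\alpha_i-\alpha_j)\Bigr|\le CD\Lambda\ell ,$$
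because the product is a rational integer and is nonzero when $r_p=1$.

Thus $w=\sum v_p$ satisfies (9), and $N\le C\Lambda^2$.

### 5.4. The structure at the remaining primes

Let $q$ be the product of the primes in $(X,2X]$ with $r_p>1$, and suppose $q>1$. Fix $\alpha\in Z$. The automorphisms of $\overline{\mathbb Q}$ that preserve $\mu_q\alpha\cong\mathbb Z/q$ act on it through a group $\mathcal G$ of affine maps.

The group $\mathcal G$ contains no nontrivial translation. Otherwise it would contain one of prime order $p$, and we would have $r_p=p$. So $\mathcal G$ is isomorphic to its group of linear parts $H\subset(\mathbb Z/q)^\times$.

The order of $H$ is prime to $q$, since $p\nmid p'-1$ for odd primes $p,p'\in(X,2X]$. Averaging an orbit therefore gives a fixed point $\beta\in\mu_q\alpha$. Write $\alpha=\zeta\beta$. Then
$$Z\cap\mu_q\beta=\{\zeta^u\beta:u\in H\}.$$
Since $r_p>1$ for each $p\mid q$, the root of unity $\zeta$ has order exactly $q$.

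For $u\in\mathbb Z/q$, let $Z_u$ be the Galois orbit of $\zeta^u\beta$. An automorphism that sends one element of $\mu_q\beta$ to another preserves that set. Hence $Z_u=Z_{u'}$ if and only if $u'\in uH$. For $p\mid q$ put
$$E_p=\{u\in(\mathbb Z/q)^\times:u\equiv1\bmod q/p\}.$$
Then $r_p=|H\cap E_p|$, which divides $p-1$.

Let $u\in E_p$. The numbers $\alpha$ and $\zeta^u\beta$ have the same stabilizer in the Galois group. So $\sigma\alpha\mapsto\sigma(\zeta^u\beta)$ is a bijection $Z\to Z_u$, and it multiplies each element by a $p$-th root of unity. The minimal polynomials of $Z$ and $Z_u$ are therefore congruent modulo $1-e^{2\pi i/p}$. Having integer coefficients, they are congruent modulo $p$. Thus
$$p^D\mid\operatorname{Res}(Z,Z_u)\qquad(u\in E_p). \tag{10}$$

Put $S_p=\mu_pZ\setminus Z$. It has $n_pD$ elements, where $n_p=p/r_p-1\le X$. It consists of:

* $j_p:=(p-1)/r_p-1$ orbits $Z_u$ with $u\in E_p$;
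* one further orbit, whose index is $0$ modulo $p$ and $1$ modulo $q/p$.

The further orbit lies in no $S_{p'}$ with $p'\ne p$, since all indices occurring in $S_{p'}$ are nonzero modulo $p$. Consequently, if $S_p$ meets $S_{p'}$ and $p'\neq p$, then $S_p$ contains an orbit $Z_u$ with $u\in E_{p'}$.

### 5.5. Primes with $1<r_p<p-1$

Suppose there are $N$ such primes; in this subsection $p,p'$ range over them. Here $j_p\ge1$, so $n_p\ge1$ and $j_p\ge n_p/2$. Let $d_p\ge1$ be the number of $p'$, including $p$ itself, for which $S_p\cap S_{p'}\ne\emptyset$.

By (10) and the last paragraph, $\operatorname{Res}(Z,S_p)$ is divisible by $p^{Dj_p}$, and by $(p')^D$ for $d_p-1$ other primes $p'$. Hence
$$\log|\operatorname{Res}(Z,S_p)|\ge D\ell(j_p+d_p-1)\ge\tfrac12D\ell\max(n_p,d_p). \tag{11}$$

Give each $\gamma\in\mu_pZ$ the weight $h_p(\gamma)=\max\{h(\alpha'):\alpha'\in Z\cap\mu_p\gamma\}$. Since $p\sum t_i\le\varepsilon$, we have $h_p(Z)\le3\varepsilon$ and $h_p(S_p)\le3n_p\varepsilon$. Let $v'$ and $w_p$ be the vectors of $(Z,h_p)$ and $(S_p,h_p)$. By (6), (7) and (8),
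$$\|v'\|^2\le CD\Lambda\ell,\qquad\langle v',w_p\rangle\le3n_pD\varepsilon .$$

Let $\Pi$ be the orthogonal projection onto the coordinates of $\ell^2$ whose index is divisible by $p$. The weight $h_p$ is constant on each $\mu_p$-orbit in $\mu_pZ$, and each such orbit contains $r_p$ points of $Z$. So $v'+w_p=(n_p+1)\Pi v'$. Expanding the inner products gives
$$\|w_p\|^2=n_p\|v'\|^2+(n_p-1)\langle v',w_p\rangle\le Cn_pD\Lambda\ell. \tag{12}$$

Now put $w=\sum_pw_p/\sqrt{n_pd_p}$. By (7) and (11),
$$\langle v,w_p\rangle\le3n_pD\varepsilon-\tfrac12D\ell\max(n_p,d_p)\le-\tfrac14D\ell\sqrt{n_pd_p}.$$
This is the first condition in (9).

For the second, expand $\|w\|^2$ over ordered pairs $(p,p')$. By (12), the pairs with $S_p\cap S_{p'}\ne\emptyset$ contribute at most
$$CD\Lambda\ell\sum\frac1{\sqrt{d_pd_{p'}}}\le CD\Lambda\ell\sum\frac12\Bigl(\frac1{d_p}+\frac1{d_{p'}}\Bigr)=CD\Lambda\ell N .$$
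By (7), each remaining pair contributes at most $3D\varepsilon\sqrt{n_pn_{p'}}\le3DX\varepsilon$. So (9) holds, and $N\le C\Lambda^2$.

### 5.6. Primes with $r_p=p-1$

Suppose there are $N$ such primes, with product $q_0$. For a nonempty finite multiset $S\subset\mathbb C^\times$, put
$$s_n(S)=\sum_{\gamma\in S}e^{in\arg\gamma},\qquad\psi_S(x)=\sum_{\gamma\in S}\Bigl(\Bigl\{x-\frac{\arg\gamma}{2\pi}\Bigr\}-\frac12\Bigr),$$
where braces denote the fractional part. Then
$$\frac1{2\pi^2}\sum_{n\ge1}\frac{|s_n(S)|^2}{n^2}=\int_0^1\psi_S^2\ge\frac1{12}. \tag{13}$$
The equality is Parseval's identity. For the inequality, note that $\psi_S(x)\equiv|S|x+b\pmod1$ for a constant $b$. So $|\psi_S(x)|$ is at least the distance from $|S|x+b$ to $\mathbb Z$.

We have $E_p\subset H$ for each $p\mid q_0$. Hence $Z$ is a disjoint union of sets $\gamma\cdot\{\text{primitive }q_0\text{-th roots of unity}\}$, with $\gamma$ running over some set $S$. Thus $s_n(Z)=R(n)s_n(S)$, where $R(n)$ is the Ramanujan sum modulo $q_0$. It satisfies
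$$R(n)^2=\prod_{p\mid(n,q_0)}(p-1)^2=\sum_{d\mid(n,q_0)}\ \prod_{p\mid d}p(p-2).$$
Apply (13) to $Z$, and to the multiset of $d$-th powers of elements of $S$ for each $d\mid q_0$. This gives
$$\int_0^1\psi_Z^2=\sum_{d\mid q_0}\ \prod_{p\mid d}\Bigl(1-\frac2p\Bigr)\cdot\frac1{2\pi^2}\sum_{n\ge1}\frac{|s_{dn}(S)|^2}{n^2}\ge\frac1{12}\prod_{p\mid q_0}\Bigl(2-\frac2p\Bigr)\ge\frac{(4/3)^N}{12}.$$

For an upper bound we use the classical count of roots of a sparse polynomial in a sector (see [K]). Let $k$ be the number of terms of $f$. On a ray from $0$, the function $\operatorname{Re}f$ is a nonzero real polynomial in $|z|$ with at most $k$ terms. By Descartes' rule it has at most $k-1$ positive zeros. So on a ray containing no root, $\arg f$ changes by at most $\pi k$.

By the argument principle, a sector of angle $2\pi\tau$ bounded by two such rays contains $D\tau$ roots, up to an error of at most $k$. Thus, away from its jumps, $\psi_Z$ has oscillation at most $k$. Its mean is zero, so $|\psi_Z|\le k$ almost everywhere.

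Since $k\le\|f\|^2$, we obtain $(4/3)^N\le12\|f\|^4$. Hence $N\le C\Lambda$.

### 5.7. Conclusion

By §§5.3, 5.5 and 5.6, the interval $(X,2X]$ contains at most $C\Lambda^2$ primes. By Chebyshev's estimate it contains at least $cX/\log X=cA\Lambda^2$. For large $A$ this is a contradiction. Hence $m(f)>a/(A\Lambda^3)$. Since $\Lambda\le3\log\|f\|$, Theorem 2 follows. ∎
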